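\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\eps}{\varepsilon}

\title[Random colourings are the hardest to tile]{Random colourings are the hardest to tile with monochromatic degenerate graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\FF=\{F_1,F_2,\dots\}$ be an arbitrary sequence of $d$-degenerate graphs with $|V(F_i)|=i$. We determine, up to a factor depending only on $r$ and $d$, how many monochromatic copies of members of $\FF$ are needed to partition every $r$-edge-coloured complete graph on at most $n$ vertices. The answer is given by a domination parameter of $\FF$, and it is attained, up to such a factor, by a uniformly random $2$-colouring. In particular, we characterize the degenerate sequences with finite tiling number, and show that finiteness does not depend on the number of colours. Nothing is assumed about the maximum degree. A conjecture of Grinshpun and S\'ark\"ozy and a problem of Corsten and Mendon\c{c}a are settled as special cases.
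\end{abstract}

\maketitle

\section{Introduction}

How many monochromatic pieces of a prescribed shape are needed to partition the vertices of an edge-coloured complete graph? Lehel predicted that for two colours one red and one blue cycle always suffice, and this was confirmed in full by Bessy and Thomass\'e \cite{BT}. For $r$ colours, Erd\H os, Gy\'arf\'as and Pyber \cite{EGP} showed that $O(r^2\log r)$ cycles are enough, however large the graph is. The survey \cite{Gy} describes the many results that followed.

Grinshpun and S\'ark\"ozy \cite{GS} replaced cycles by general graphs. A \emph{graph sequence} is a family $\FF=\{F_1,F_2,\dots\}$ in which $F_i$ has $i$ vertices. A \emph{monochromatic $\FF$-tiling} of an edge-coloured complete graph is a partition of its vertex set into monochromatic copies of members of $\FF$, and its \emph{size} is the number of copies. Let $\tau_r(\FF,n)$ be the least $s$ such that every $r$-edge-coloured complete graph on at most $n$ vertices has such a tiling of size at most $s$. The \emph{tiling number} of $\FF$ is $\tau_r(\FF)=\sup_n\tau_r(\FF,n)$.

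Call $\FF$ \emph{$\Delta$-bounded} if all its members have maximum degree at most $\Delta$. Grinshpun and S\'ark\"ozy proved that such sequences satisfy $\tau_2(\FF)\le\exp(O(\Delta\log\Delta))$ for $\Delta\geq 2$, gave examples with $\tau_2(\FF)\geq\exp(\Omega(\Delta))$, and proposed the following.

\begin{conjecture}[Grinshpun--S\'ark\"ozy \cite{GS}]\label{con:GS}
For each $r$ there is $C_r$ such that $\tau_r(\FF)\le\exp(\Delta^{C_r})$ whenever $\FF$ is $\Delta$-bounded and $\Delta\geq2$.
\end{conjecture}

Corsten and Mendon\c{c}a \cite{CM} obtained a bound which is triple exponential in a power of $\Delta$. Gir\~ao and Janzer then found the correct order of the exponent in the bipartite case.

\begin{theorem}[Gir\~ao--Janzer \cite{GJ}]
If $\FF$ is a $\Delta$-bounded sequence of bipartite graphs, then $\tau_r(\FF)\le\exp(O_r(\Delta))$.
\end{theorem}

Behind these results lies the question of which sequences have finite tiling number at all. A tiling of bounded size contains a tile of linear order, so the natural setting is a class with linear Ramsey numbers. By a theorem of Lee \cite{Lee}, the \emph{$d$-degenerate} graphs, in which every non-empty subgraph has minimum degree at most $d$, form such a class. We call $\FF$ $d$-degenerate if all its members are. Here both behaviours occur. Pokrovskiy noticed that stars have infinite tiling number (see \cite{CM}), whereas Gir\~ao and Janzer \cite{GJ} announced that boundedly many $1$-subdivisions of cliques always suffice. Corsten and Mendon\c{c}a asked whether some growth of the degrees can always be tolerated.

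\begin{problem}[Corsten--Mendon\c{c}a \cite{CM}]\label{prob:CM}
Does some function $g(i)\to\infty$ have the property that, for all $r$ and $d$, every $d$-degenerate sequence with $\Delta(F_i)\le g(i)$ satisfies $\tau_r(\FF)<\infty$?
\end{problem}

We determine the order of magnitude of $\tau_r(\FF,n)$ for every degenerate sequence. The relevant parameter turns out to be domination, not maximum degree. We say that a set $J$ \emph{dominates} a vertex if that vertex has a neighbour in $J$.

\begin{definition}
A graph on $m$ vertices is \emph{diffuse} if, for every $j\geq1$, every set of at most $j$ vertices leaves at least $\lfloor m/4^j\rfloor$ vertices undominated. Let $\sigma(\FF,n)$ be the least $s$ such that for every $m\le n$, some disjoint union of at most $s$ members of $\FF$ (repetitions allowed) is a diffuse graph on $m$ vertices.
\end{definition}

Let $\tau^*(\FF,n)$ be the least $s$ such that for every $m\le n$, a uniformly random $2$-edge-colouring of $K_m$ has a monochromatic $\FF$-tiling of size at most $s$ with probability at least $1/2$. Our main result is as follows.

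\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $r\geq2$, all $d,n\geq1$ and every $d$-degenerate graph sequence $\FF$,
\[
C^{-1}\sigma(\FF,n)\le\tau^*(\FF,n)\le\tau_r(\FF,n)\le\exp\big((rd)^C\big)\,\sigma(\FF,n).
\]
\end{theorem}

Thus no colouring with $r$ colours, however carefully it is tailored to $\FF$, beats random $2$-colourings by more than a constant factor. Letting $n\to\infty$ gives a classification.

\begin{corollary}
For a $d$-degenerate graph sequence $\FF$, the following are equivalent.
\begin{enumerate}[(i)]
\item $\tau_r(\FF)$ is finite for every $r$.
\item $\tau_2(\FF)$ is finite.
\item $\tau^*(\FF,n)$ is bounded.
\item $\sigma(\FF,n)$ is bounded.
\end{enumerate}
\end{corollary}

For example, the forest of stars of orders about $m/2,m/4,m/8,\dots$ is diffuse, because any $j$ vertices miss one of its $j+1$ largest components. These forests have linear maximum degree and finite tiling number. On the other hand, a diffuse star forest needs $\Omega(\log m)$ components. Hence the forests consisting of about $\sqrt{\log m}$ equal stars have infinite tiling number, although their maximum degree is sublinear. The next criterion can be checked one graph at a time.

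\begin{corollary}\label{cor:lambda}
Let $r\geq 2$, let $\lambda\geq1$ and let $\FF$ be a $d$-degenerate sequence. Suppose that for all $m,j\geq 1$, every set of at most $j$ vertices of $F_m$ leaves at least $\lfloor m/4^{\lambda j}\rfloor$ vertices undominated. Then $\tau_r(\FF)\le\lambda\exp((rd)^{O(1)})$. The hypothesis holds if $\Delta(F_m)\le\lambda m/\log_2m$ for all $m\geq2$.
\end{corollary}

This answers Problem \ref{prob:CM}, and the case $d=\lambda=\Delta$ is Conjecture \ref{con:GS}. It also gives the result on subdivided cliques, since their orders are the triangular numbers and every positive integer is a sum of at most three of these. Almost all of the work goes into the following special case of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:diffuse}
If $r\geq2$ and $\FF$ is a sequence of diffuse $d$-degenerate graphs, then $\tau_r(\FF)\le\exp((rd)^{O(1)})$.
\end{theorem}

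\subsection{Connection to the Ramsey numbers of degenerate graphs}

Burr and Erd\H os \cite{BE} conjectured that an $n$-vertex $d$-degenerate graph has Ramsey number at most $c(d)n$. Lee \cite{Lee} proved this with $c(d)$ double exponential in $d$, and Chen and Lin \cite{CL} recently reduced it to $2^{O(d^2)}$. Sudakov \cite{Sud} conjectured that $2^{O(d)}$ is the truth. The corresponding statement for graphs of maximum degree $d$ is a recent theorem of Dragani\'c and Sudakov \cite{DS}.

Theorem \ref{thm:main} contains a Ramsey bound of this kind. Given a $d$-degenerate graph $H$ on $n\geq2$ vertices, let $F_m$ be edgeless for $m<n$, and let it be $H$ with $m-n$ isolated vertices added for $m\geq n$. Then $\sigma(\FF,N)\le3$ for all $N$. If $N\geq3\exp((rd)^C)n$, then the resulting tiling of $K_N$ has a tile with at least $n$ vertices, and this tile contains $H$.

\subsection{Sketch of the proof of Theorem \ref{thm:diffuse}}

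The outer structure is the absorption method of \cite{EGP}, iterated in the manner of \cite{BCFPS} and \cite{CM}. We keep sets $B_1,\dots,B_h$ from which a small proportion of the vertices may be borrowed, together with a much smaller set $Z$ of vertices still to be covered. Call $z\in Z$ \emph{attached} if some colour is dense between $d+1$ of the sets $B_i$ and from $z$ to each of them. If many vertices are not attached, they supply a new set $B_{h+1}$. By Ramsey's theorem this happens only boundedly often, so the task is to cover the attached vertices.

As in \cite{GJ}, we cover $z$ by substituting it for a vertex of a tile. We call such a vertex a \emph{slot}. Two new difficulties arise when the degrees are unrestricted.

First, a few vertices may dominate almost the whole tile. A constant proportion of $Z$ may then be unable to use any typical slot. In a bounded union of diffuse graphs of order $m$, we find a hierarchy of increasingly rare slots, with about $m/4^{5\ell}$ groups of slots on level $\ell$ (Subsection \ref{sec:slots}). Under a random embedding, the proportion of $Z$ that cannot use the first $\ell$ levels is $O(4^{-10\ell})$. Supply therefore exceeds demand on all levels at once.

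Second, the rare slots may themselves have large degree. To put $z$ in such a slot we must steer all the slot's neighbours into the neighbourhood of $z$. This needs regular pairs whose exceptional sets are polynomially small in that degree, far smaller than the regularity lemma provides. We therefore let the colouring choose the scale. If the exceptional sets have relative size $\gamma$, then boundedly many tiles shrink the set of attached vertices by a factor $\gamma$, however small $\gamma$ is (Subsection \ref{sec:absorb}). If $\gamma$ cannot be improved, then the exceptional sets give a fixed gain in energy at the price of shrinking the sets $B_i$ by a factor $\gamma$ (Subsection \ref{sec:regular}). The two factors match, so $Z$ stays small compared with the sets $B_i$. Since the energy is bounded, so is the number of rounds.

\medskip
\noindent\textbf{Notation and remarks.} We write $v(H)$ for the order of $H$, $N(z)$ for the neighbourhood of $z$, and $d_\chi(A,B)$ for the density of colour $\chi$ between disjoint sets $A$ and $B$. Throughout Section \ref{sec:proof} we fix $r\geq2$ and $d\geq1$, and put $q=d+1$. A positive number depending only on $r$ and $d$ is \emph{moderate} if its logarithm has absolute value at most $(rd)^{O(1)}$. A product of $(rd)^{O(1)}$ such numbers is again moderate. Until Subsection \ref{sec:deduce}, $\FF$ is a fixed sequence of diffuse $d$-degenerate graphs, and a \emph{tile} is a monochromatic copy of a member of $\FF$.

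\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Preliminaries}

We begin with a random embedding of a degenerate graph which can be steered. It is a variant of Lee's random greedy process \cite{Lee}, and the moment estimate in its analysis follows his idea. Defining all the host sets from one random complete multipartite graph is an idea of Chen and Lin \cite{CL}; see also \cite{DS}.

Let $V_1,\dots,V_q$ be disjoint sets of $N$ vertices in a graph $G$, and let $D\geq2$. A \emph{frame} is a tuple $Q=(Q_1,\dots,Q_q)$ with $Q_i\in V_i^{2D}$. It is \emph{complete} if entries of different $Q_i$ are always adjacent. Assume that a uniformly random frame is complete with probability at least $\kappa>0$.

Let $H$ be a graph with a proper colouring $c:V(H)\to[q]$ and an ordering of its vertices. The earlier neighbours of a vertex are its \emph{parents}, and the later ones are its \emph{children}. Assume that the set $P(v)$ of parents of $v$ always has size at most $D$. For a frame $Q$ and $x\in\prod_{u\in P(v)}V_{c(u)}$, let $C_v(Q,x)$ be the set of vertices of $V_{c(v)}$ adjacent to all entries of $x$ and to all entries of each $Q_i$ with $i\ne c(v)$.

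For $0<\xi\le1$, a \emph{$\xi$-process} builds an embedding $f$ of $H$ as follows. Choose a uniformly random complete frame $Q$, and go through $V(H)$ in order. When $v$ is reached, let $C_v=C_v(Q,f|_{P(v)})$, and select a set $C_v'$ which is either $C_v$ itself or a subset of $C_v$ of size at least $\xi N$. In the second case we say that $v$ is \emph{steered}. The selection may depend on the past in any way. If more than half of $C'_v$ is already occupied, the process fails and stops. Otherwise $f(v)$ is a uniformly random unoccupied vertex of $C_v'$.

The set $C_v$ always contains the entries of $Q_{c(v)}$, because $Q$ is complete and $f(u)\in C_u$ for every parent $u$. Put $\omega_v=N/|C_v|\geq 1$ if $v$ is reached, and $\omega_v=0$ if not.

\begin{lemma}\label{lem:process}
Let $M=\kappa^{-1}(2/\xi)^D$ and suppose that $1\le v(H)\le N/(10M)^6$. Every $\xi$-process has the following properties.
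\begin{enumerate}[(a)]
\item $\E[\omega_v]\le M$ for every $v$.
\item Let $v\in V(H)$, and let $\mathcal A$ be a set containing a proportion $\mu$ of all pairs $(Q,x)$, where $Q$ is any frame and $x\in\prod_{u\in P(v)}V_{c(u)}$. Then the probability that $v$ is reached and $(Q,f|_{P(v)})\in\mathcal A$ is at most $M\sqrt\mu$.
\item The process embeds all of $H$ with probability at least $9/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given the past, $f(u)$ takes any particular value with probability at most $2\omega_u/(\xi N)$. Fix $v$ and let $\Omega=\prod_{u\in P(v)}\omega_u$. Conditioning successively on the history before each parent, starting with the last, we get for every $x$ that
\[
\E\big[\mathbf 1_{\{f|_{P(v)}=x\}}/\Omega\ \big|\ Q\big]\le\Big(\frac2{\xi N}\Big)^{|P(v)|},
\]
where $0/0$ is read as $0$. Let $\phi$ be a non-negative function of $(Q,x)$. Let $\Phi=\phi(Q,f|_{P(v)})$ if $v$ is reached, and $\Phi=0$ otherwise. The law of $Q$ is at most $\kappa^{-1}$ times the uniform law on all frames. Hence $\E[\Phi^2/\Omega]\le M\operatorname{avg}(\phi^2)$, where the average is over all pairs $(Q,x)$. By the Cauchy--Schwarz inequality,
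\begin{equation}\label{eq:CS}
\E[\Phi]^2\le M\operatorname{avg}(\phi^2)\,\E[\Omega].
\end{equation}

We show by induction that $\E[\omega_v^D]\le M$. If this holds for the parents of $v$, then $\E[\Omega]\le M$ by H\"older's inequality. Let $\phi=(N/|C_v(Q,x)|)^D$ if all entries of $Q_{c(v)}$ lie in $C_v(Q,x)$, and $\phi=0$ otherwise. Then $\Phi=\omega_v^D$. The set $C_v(Q,x)$ does not depend on the $2D$ entries of $Q_{c(v)}$, so averaging over these entries first gives $\operatorname{avg}(\phi^2)\le1$. Now \eqref{eq:CS} completes the induction, and (a) follows. Taking $\phi$ to be the indicator function of $\mathcal A$ gives (b).

For (c), Markov's inequality and $D\geq 2$ show that with probability at least $19/20$,
\begin{equation}\label{eq:omega}
\max_v\omega_v\le\sqrt N\qquad\text{and}\qquad\sum_v\omega_v\le\xi N/20.
\end{equation}
Condition on $Q$ and fix a set $S$ of at least $\sqrt N$ vertices. Let $X$ be the number of vertices embedded in $S$. Let $p_u\le2\omega_u|S|/(\xi N)$ be the probability, given the past, that $u$ is embedded in $S$. Since $1+(e-1)p_u\le e^{2p_u}$, we have $\E[\exp(X-2\sum_up_u)]\le1$. Under \eqref{eq:omega} we have $\sum_up_u\le|S|/10$. So the probability that \eqref{eq:omega} holds and $X>|S|/2$ is at most $e^{-0.3\sqrt N}$.

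As $v(H)\le\xi N/2$, the process never fails at a steered vertex. If it fails and \eqref{eq:omega} holds, then one of the at most $N^{D+1}$ sets $C_v(Q,x)$ has size at least $\sqrt N$ and is more than half occupied. This has probability at most $N^{D+1}e^{-0.3\sqrt N}$, which is less than $1/20$ because $N\geq(10\cdot2^D)^6$.
\end{proof}

A \emph{substitute} for a vertex $y$ of a monochromatic subgraph is a vertex outside the subgraph which is joined, in the colour of the subgraph, to all neighbours of $y$ in it.

\begin{corollary}\label{cor:ramsey}
There is a moderate $\alpha\in(0,1/2)$ with the following property. Let $U$ be a set of vertices in an $r$-edge-coloured complete graph, and let $1\le m\le\alpha|U|$. Then $U$ contains a monochromatic copy of $F_m$ with an independent set $Y$ of size at least $m/(4q)$, each member of which has at least $\alpha|U|$ substitutes in $U$.
\end{corollary}

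\begin{proof}
Let $D=4d$, $k=2Dq$, $R_0=r^{rk}$, $\kappa=R_0^{-k}/(2r)$, $M=2^D/\kappa$ and $\alpha=(10M)^{-6}/(2q)$. Note that $|U|\geq1/\alpha$. Any $R_0$ vertices contain a monochromatic $K_k$, so a random $k$-subset of $U$ is monochromatic with probability at least $R_0^{-k}$. Choose random disjoint sets $V_1,\dots,V_q\subset U$ of size $N=\lfloor|U|/q\rfloor$, and then a random frame. With probability at least $1/2$ its entries are distinct, and in that case they form a uniformly random $k$-set. Hence, for some colour and some choice of the $V_i$, a random frame is complete in that colour with probability at least $\kappa$.

Colour $F_m$ properly with $q$ colours. At least half of its vertices have degree at most $4d$, so some colour class contains a set $Y_0$ of at least $m/(2q)$ such vertices. Order $F_m-Y_0$ so that each vertex has at most $d$ parents, put $Y_0$ last, and run the process with $\xi=1$ and no steering. By Lemma \ref{lem:process}(a) and Markov's inequality, with probability at least $4/5$ at most half of the $y\in Y_0$ have $\omega_y>10M$. Take a successful outcome with this property, and let $Y=\{y\in Y_0:\omega_y\le10M\}$. Each $y\in Y$ has at least $N/(10M)-m\geq\alpha|U|$ substitutes.
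\end{proof}

\begin{corollary}\label{cor:greedy}
For $0<\delta<1$, any set $U$ of vertices contains at most $\lceil2\alpha^{-1}\log(1/\delta)\rceil$ disjoint tiles which cover all but at most $\delta|U|$ of its vertices.
\end{corollary}

\begin{proof}
While $n\geq1$ vertices remain, we can remove a tile of order $\max(1,\lfloor\alpha n\rfloor)\geq\alpha n/2$.
\end{proof}

\subsection{Constructing the reservoirs}

Let $\theta=\alpha/8$. A pair $(A,W)$ of disjoint vertex sets is a \emph{reservoir} if, for every $W'\subset W$ with $|W'|\geq(1-\theta)|W|$, the set $A\cup W'$ can be partitioned into at most two tiles. We find reservoirs by a standard density increment (compare \cite{PRR}).

\begin{lemma}\label{lem:reservoir}
There is $\zeta\in(0,1/2)$, with $\log(1/\zeta)$ moderate, such that every non-empty set $U$ of vertices contains a reservoir $(A,W)$ with $|W|\geq\zeta|U|$.
\end{lemma}

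\begin{proof}
If $|U|<1/\alpha$, let $A$ be empty and let $W$ be a single vertex. Otherwise apply Corollary \ref{cor:ramsey} with $m=\lfloor\alpha|U|\rfloor$ to get a tile $F$ and a set $Y$. Form a bipartite graph by joining each $y\in Y$ to its substitutes. By averaging, it has an induced subgraph of density at least $\alpha$ with both sides of size $|Y|$.

Suppose that we have a pair of sets of size $t$ and density $\rho\geq\alpha$, in which two subsets of size at least $\theta t$ have density at most $\alpha/2$. By averaging, we may take these subsets to have size $\lceil\theta t\rceil$. They cut the pair into four blocks, one of which has density at least $\rho+\theta^2\alpha/2$. That block contains a pair of sets of size $\lceil\theta t\rceil$ with at least this density. We pass to this pair and repeat. This can happen at most $2/(\theta^2\alpha)$ times. We end with a pair of sets of size $t\geq\theta^{2/(\theta^2\alpha)}|Y|$ in which any two subsets of size at least $\theta t$ have density greater than $\alpha/2=4\theta$.

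Fewer than $\theta t$ vertices on each side have degree at most $4\theta t$. Delete $\lceil\theta t\rceil-1$ vertices from each side, including these. Let $Y'\subset Y$ and $W$ be the remaining sets. Then $|W|\geq\zeta|U|$ for a suitable $\zeta$. Fix $Y_1\subset Y'$ of size $\lceil(1-\theta)|W|\rceil$, and let $A=V(F)\setminus Y_1$.

Let $W'\subset W$ have size at least $(1-\theta)|W|$. Then $0\le|W'|-|Y_1|\le\alpha|W'|$. By Corollary \ref{cor:ramsey}, removing at most one tile from $W'$ leaves a set $W_1$ of size $|Y_1|$. The bipartite graph between $Y_1$ and $W_1$ has minimum degree at least $\theta t$. If it had no perfect matching, Hall's theorem would give non-empty sets $S\subset Y_1$ and $S'\subset W_1$ with $|S|+|S'|>|Y_1|$ and no edge between them. The minimum degree would force $|S|,|S'|\geq\theta t$, a contradiction. So there is a perfect matching. As $Y_1$ is independent in $F$, we can make all the corresponding substitutions at once, and we obtain a tile on $A\cup W_1$.
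\end{proof}

\subsection{Finding slots}\label{sec:slots}

The next lemma is the only place where diffuseness is used.

\begin{lemma}\label{lem:slots}
Let $b\geq1$ be an integer, $D=3d$ and $s=bD$. Let $\ell_0\le\ell_1$ be integers with $4^{\ell_0}\geq16s^3$, and let $m\geq4^{100\ell_1}$. Let $H$ be the disjoint union of $s$ copies of $F_m$. Then $H$ has an ordering in which every vertex has at most $D$ parents, an initial segment $T$, and disjoint sets $Y_\ell\subset V(H)\setminus T$ for $\ell_0\le\ell\le\ell_1$, whose members we call \emph{slots}, such that the following hold.
\begin{enumerate}[(i)]
\item Every vertex outside $T$ has degree at most $\sqrt m$.
\item No two slots have a common child, and no slot is a parent or a grandparent of another.
\item $Y_\ell$ is the disjoint union of $k_\ell=\lfloor m/4^{5\ell}\rfloor$ \emph{packets}. Each packet consists of $b\ell$ slots with pairwise disjoint sets of parents.
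\end{enumerate}
\end{lemma}

\begin{proof}
Let $T_0$ be the set of vertices of degree greater than $\sqrt m$, so $|T_0|\le2ds\sqrt m$. Starting from $T_0$, repeatedly add a vertex with more than $2d$ neighbours in the current set, and let $T$ be the final set. After $k$ additions the set spans at least $2dk$ edges and at most $d(|T_0|+k)$ edges. Hence $|T|\le2|T_0|\le4ds\sqrt m$. Order each of $H[T]$ and $H-T$ so that every vertex has at most $d$ earlier neighbours within it, and put $T$ first. Every vertex now has at most $3d$ parents, and (i) holds.

Say that two vertices \emph{conflict} if they have a common child, or if one is a parent or a grandparent of the other. There are at most $(\binom D2+D+D^2)sm\le2s^3m$ conflicting pairs.

We choose the slots one at a time, packet by packet, for $\ell=\ell_1,\ell_1-1,\dots,\ell_0$. When choosing a slot of $Y_\ell$, we exclude:
\begin{itemize}
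\item the vertices of $T$, of which there are at most $m/16^\ell$;
\item the vertices with more than $16^\ell$ conflicts, of which there are at most $4s^3m/16^\ell$;
\item the slots already chosen and the vertices in conflict with them, of which there are at most $\sum_{i\geq\ell}bi\,k_i(16^i+1)\le m/16^\ell$.
\end{itemize}
In total we exclude at most $6s^3m/16^\ell<\lfloor m/4^\ell\rfloor$ vertices. Let $J$ be the set of parents of the slots already in the current packet. Then $|J|\le s\ell$, so some copy of $F_m$ contains at most $\ell$ vertices of $J$. Since $F_m$ is diffuse, $J$ leaves at least $\lfloor m/4^\ell\rfloor$ vertices undominated. One of these is not excluded, and we take it as the next slot.
\end{proof}

\subsection{The absorption process}\label{sec:absorb}

The point of the following lemma is that the number $s$ of copies does not depend on $\gamma$.

\begin{lemma}\label{lem:absorb}
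Let $p\in(0,1/2)$ be moderate and let $\xi=p^{6dq}$. There are moderate $s\in\mathbb N$ and $\eta_0>0$ such that the following is true. Let $V_1,\dots,V_q,Z$ be disjoint sets of vertices in a graph $G$, with $|V_i|=N$ for all $i$. Suppose that an integer $m$ and a real number $\gamma$ satisfy the conditions below.
\begin{enumerate}[(1)]
\item Every $z\in Z$ has at least $pN$ neighbours in each $V_i$.
\item If $i\ne j$ and $S\subset V_j$ has size at least $\xi N$, then at most $\gamma N$ vertices of $V_i$ have fewer than $p|S|$ neighbours in $S$.
\item $|Z|\le\eta_0m$, $m\le\eta_0N$ and $1/m\le\gamma\le\eta_0$.
\end{enumerate}
Then $G[Z\cup V_1\cup\dots\cup V_q]$ contains $s$ disjoint copies of $F_m$ which cover all but at most $\gamma^{1/20}|Z|$ vertices of $Z$.
\end{lemma}

\begin{proof}
Let $D=3d$, so that $\xi=p^{2Dq}$, and put
\[
\beta=(\xi/2)^D,\quad b=\lceil20/\beta\rceil,\quad s=bD,\quad\kappa=(\xi/2)^{2Dq},\quad M=\kappa^{-1}(2/\xi)^D.
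\]
Let $\ell_0$ be the least integer with $4^{\ell_0}\geq(100s)^4$, and let $\eta_0=(4^{\ell_0}M)^{-100}$. Write $g=\gamma^{-1/100}$, and let $\ell_1$ be the largest integer with $4^{\ell_1}\le g$. By (3),
\[
g\geq(100s)^4M,\qquad\ell_1\geq\ell_0,\qquad m\geq g^{100},\qquad sm\le N/(10M)^6.
\]
Take $H$, its ordering, $T$ and the sets $Y_\ell$ from Lemma \ref{lem:slots}, and colour $H$ properly with $q$ colours.

A random frame is complete with probability at least $\kappa$. To see this, choose its $2Dq$ entries one by one. Maintain that after $k$ choices, each $V_i$ has at least $p^kN$ vertices adjacent to all chosen entries outside $V_i$. By (2), there are at least $\xi N-q\gamma N\geq\xi N/2$ choices at each step. Hence Lemma \ref{lem:process} applies.

\medskip\noindent\emph{The embedding.} For every $z\in Z$ and every slot $y$, give $z$ a \emph{ticket} for $y$ with probability $\pi=g^7/m$, independently. The tickets keep small the number of slots that any one $z$ can use. We now run a $\xi$-process. Call a vertex $v$ of $H$ \emph{bad for $z$} if $v$ is reached and $|C_v\cap N(z)|<\xi N$.

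First embed $T$ without steering. A slot is \emph{viable} for $z$ if all its parents in $T$ are embedded in $N(z)$. The \emph{level} of $z$ is the least $\ell\in[\ell_0,\ell_1]$ such that at least $k_\ell/2$ slots of $Y_\ell$ are viable for $z$. If there is no such $\ell$, the level is $\infty$. Let $Z_\ell$ be the set of vertices of level $\ell$. (If the process fails inside $T$, let all $Z_\ell$ be empty.)

Then embed the remaining vertices. A slot \emph{fits} $z$ if all its parents are embedded in $N(z)$. We follow two rules.
\begin{itemize}
\item When a slot $y\in Y_\ell$ is reached, look for an unassigned $z\in Z_\ell$ such that $y$ fits $z$ and $z$ has a ticket for $y$. If there is one, \emph{assign} the first such $z$ to $y$. In either case, $y$ itself is embedded in $C_y$ as usual.
\item When a child $v$ of a slot with an assigned vertex $z$ is reached, and $v$ is not bad for $z$, steer $v$ into $C_v\cap N(z)$.
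\end{itemize}
No other vertex is steered. By Lemma \ref{lem:slots}(ii), the second rule is unambiguous and no parent of a slot is steered.

Suppose that the process succeeds. Whenever $z$ is assigned to $y$ and no child of $y$ is bad for $z$, the vertex $z$ is adjacent to the images of all neighbours of $y$. Since the slots are pairwise non-adjacent, we may replace $f(y)$ by $z$ for all such pairs at once. This gives a copy of $H$. We show that with positive probability it covers enough of $Z$.

\medskip\noindent\emph{Two estimates.} Fix $z\in Z$ and $v\in V(H)$. For a uniformly random pair $(Q,x)$, the set $C_v(Q,x)\cap N(z)$ arises from $V_{c(v)}\cap N(z)$ by intersecting with the neighbourhoods of fewer than $2Dq$ independent random vertices of other parts. By (1) and (2), it has size less than $\xi N$ with probability at most $2Dq\gamma$. For each fixed choice of tickets we are running a $\xi$-process, so Lemma \ref{lem:process}(b) gives
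\begin{equation}\label{eq:bad}
\PP(v\text{ is bad for }z\mid\text{tickets})\le M\sqrt{2Dq\gamma}\le g^{-30}.
\end{equation}

Next, for each parent $u$ of a slot, let $I_u=1$ if $u$ is embedded in $N(z)$, or is bad for $z$, or is never embedded. Let $I_u=0$ otherwise. Since $u$ is not steered and $sm\le\xi N/2$, we have $I_u=1$ with probability at least $\xi/2$ given any history before $u$. Hence the $I_u$ stochastically dominate independent Bernoulli variables of mean $\xi/2$. The same holds for the $I_u$ with $u\notin T$ after conditioning on the frame and the embedding of $T$.

\medskip\noindent\emph{Claim 1.} Let $\ell_0\le\ell\le\ell_1$. The probability that $T$ is embedded and $z$ has level greater than $\ell$ is at most $4\cdot4^{-10\ell}$.

\smallskip\noindent\emph{Proof of Claim 1.} Consider a packet in $Y_\ell$. Its slots have disjoint sets of parents. So the probability that each of them has a parent $u\in T$ with $I_u=0$ is at most $(1-\beta)^{b\ell}\le4^{-10\ell}$. By \eqref{eq:bad}, the probability that one of them has a parent which is bad for $z$ is at most $s\ell g^{-30}\le4^{-10\ell}$. If $T$ is embedded and neither event occurs, the packet contains a viable slot. If the level of $z$ exceeds $\ell$, then more than half of the packets in $Y_\ell$ contain no viable slot. The claim follows from Markov's inequality. $\Box$

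\smallskip
For $\ell>\ell_0$, Claim 1 gives $\E[|Z_\ell|]\le4^{11}4^{-10\ell}m$. Also $|Z_{\ell_0}|\le|Z|\le m/4^{6\ell_0}$. By Markov's inequality and a union bound, with probability at least $9/10$,
\begin{equation}\label{eq:demand}
|Z_\ell|\le m/4^{6\ell}\qquad\text{for all }\ell_0\le\ell\le\ell_1.
\end{equation}

Say that $y\in Y_\ell$ is \emph{offered} to $z\in Z_\ell$ if, when $y$ is reached, $z$ is unassigned, $y$ fits $z$, and no other vertex is eligible to be assigned to $y$. Call $z$ \emph{unlucky} if the process succeeds and one of the following happens.
\begin{enumerate}[(A)]
\item The level of $z$ is $\infty$.
\item The level $\ell$ of $z$ is finite, but fewer than $\beta k_\ell/8$ slots of $Y_\ell$ fit $z$.
\item At least $m/g^6$ slots are offered to $z$, but $z$ is never assigned.
\item $z$ has a ticket for a slot with a child that is bad for $z$.
\end{enumerate}

\smallskip\noindent\emph{Claim 2.} Each $z\in Z$ is unlucky with probability at most $g^{-5}/10$.

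\smallskip\noindent\emph{Proof of Claim 2.} By Claim 1 and $4^{\ell_1}>g/4$, case (A) has probability at most $4^{11}g^{-10}$.

For (B), condition on the frame and the embedding of $T$, and suppose that $z$ has level $\ell$. Then $k\geq k_\ell/2\geq m/(4g^5)$ slots of $Y_\ell$ are viable for $z$. Let $X$ count those which have $I_u=1$ for all parents $u\notin T$. If the $I_u$ were independent with mean $\xi/2$, then $X$ would have mean at least $\beta k$. By Lemma \ref{lem:slots}(i), it would have variance at most $k(1+D\sqrt m)$. As $X$ is increasing in the $I_u$, Chebyshev's inequality gives
\[
\PP(X<\beta k_\ell/4)\le\frac{4(1+D\sqrt m)}{\beta^2k}\le g^{-30}.
\]
If the process succeeds, every slot counted by $X$ either fits $z$ or has a parent that is bad for $z$. Now drop the conditioning. By \eqref{eq:bad}, for each $\ell$ the probability that more than $\beta k_\ell/8$ slots of $Y_\ell$ have such a parent is at most $8s\ell g^{-30}/\beta\le4^\ell g^{-30}$. Summing over $\ell$, we find that (B) has probability at most $3g^{-29}$.

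For (C), reveal the tickets for each slot only when that slot is reached, and reveal the ticket of $z$ last. Each offer then leads to the assignment of $z$ with conditional probability $\pi$. So (C) has probability at most $(1-\pi)^{m/g^6}\le e^{-g}$.

For (D), note that each of the $sm$ vertices of $H$ is a child of at most one slot. By \eqref{eq:bad}, case (D) has probability at most $sm\pi g^{-30}\le g^{-22}$. The four bounds sum to less than $g^{-5}/10$. $\Box$

\smallskip
Hence there is an outcome in which the process succeeds, \eqref{eq:demand} holds, and at most $g^{-5}|Z|=\gamma^{1/20}|Z|$ vertices are unlucky. Let $z$ be a vertex which is not unlucky, and let $\ell$ be its level. Suppose that $z$ is never assigned. Then every slot of $Y_\ell$ which fits $z$ and receives no assignment is offered to $z$. There are at least
\[
\beta k_\ell/8-m/4^{6\ell}\geq m/4^{6\ell}\geq m/g^6
\]
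such slots, so (C) holds, a contradiction. Thus $z$ is assigned to a slot. Since (D) fails, $z$ belongs to the final copy of $H$.
\end{proof}

\subsection{Regularity at a given scale}\label{sec:regular}

From now on, let
\[
R=r^{r(q+1)},\qquad p=\frac1{8rR^{q+1}},\qquad\xi=p^{6dq},\qquad\eps=\xi/10.
\]
These numbers are moderate, and every $r$-edge-coloured $K_R$ contains a monochromatic $K_{q+1}$.

Let $\BB=(B_1,\dots,B_h)$ be a tuple of disjoint non-empty vertex sets. Let $\mathcal Q(\BB)$ be the probability that a uniformly random element of $B_1\times\dots\times B_h$ contains a monochromatic $K_{q+1}$. Define
\[
\mathcal E(\BB)=\sum_{i<j}\sum_\chi d_\chi(B_i,B_j)^2\qquad\text{and}\qquad\Psi(\BB)=\mathcal Q(\BB)-\frac{\mathcal E(\BB)}{2R^2}.
\]
A \emph{descent of order $t$} from $\BB$ is a tuple $\BB'$ of sets $B'_i\subset B_i$, each of size $t$, with $\Psi(\BB')\le\Psi(\BB)-\eps^4/(2R^2)$. The next lemma is an energy increment over boxes, in the spirit of Duke, Lefmann and R\"odl \cite{DLR}. What matters is that the gain does not depend on $t$.

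\begin{lemma}\label{lem:descent}
Suppose that all $B_i$ have size $N$, and that there is no descent of order $t$, where $1\le t\le\eps N$. Then there are sets $X_i\subset B_i$ of size less than $\eps N$ with the following property. For all $i\ne j$, every colour $\chi$ and every $S\subset B_j$ of size at least $\eps N$, fewer than $t$ vertices $x\in B_i\setminus X_i$ satisfy $d_\chi(\{x\},S)\le d_\chi(B_i,B_j)-\eps$.
\end{lemma}

\begin{proof}
Call a $t$-subset $A$ of $B_i$ \emph{deviant} if $d_\chi(A,S)\le d_\chi(B_i,B_j)-\eps$ for some $j\ne i$, some colour $\chi$ and some $S\subset B_j$ with $|S|\geq\eps N$. By averaging, we may take $|S|=\lceil\eps N\rceil$. Let $X_i$ be the union of a maximal family of disjoint deviant subsets of $B_i$. It is enough to show that $|X_i|<\eps N$ for all $i$.

If not, some $B_i$ contains a family of disjoint deviant sets of total size between $\eps N$ and $2\eps N$. Partition $B_1\times\dots\times B_h$ into boxes as follows. For each $A$ in the family, with its $j$ and $S$, take the two boxes obtained by replacing $B_i$ with $A$, and $B_j$ with $S$ or $B_j\setminus S$. Take one more box, in which $B_i$ is replaced with the part not covered by the family. Every side of every box has size at least $t$.

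Choose a box with probability proportional to its size, and let $\BB'$ consist of independent uniformly random $t$-subsets of its sides. A random element of $\prod_iB_i'$ is then a uniformly random element of $\prod_iB_i$. So $\mathcal Q$ and all the densities are unchanged in expectation. Consequently, $\E[\mathcal E(\BB')]-\mathcal E(\BB)$ is the expected sum of the squared changes of the densities.

With probability at least $\eps^2$, the chosen box has a deviant set $A$ and its set $S$ as sides. Given such a box, one of the densities decreases by at least $\eps$ in expectation. Hence $\E[\mathcal E(\BB')]\geq\mathcal E(\BB)+\eps^4$. Some outcome is therefore a descent of order $t$, a contradiction.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:diffuse}}

Take $s$ and $\eta_0$ from Lemma \ref{lem:absorb}. Decreasing $\eta_0$ if necessary, we may assume that $\eta_0\le\eps$. Choose a moderate $\eta\le\eta_0/2$ with
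\begin{equation}\label{eq:eta}
40rR^qs\eta\le\min(\eps,\theta/2).
\end{equation}

Consider an $r$-edge-coloured complete graph on $n$ vertices. We work in rounds. Between rounds we have reservoirs $(A_1,W_1),\dots,(A_h,W_h)$, a tuple $\BB=(B_1,\dots,B_h)$, an integer $N$ and a collection of disjoint tiles. Let $Z$ be the set of vertices that lie in no tile, no $A_i$ and no $W_i$. We maintain the following conditions.
\begin{enumerate}[label=(I\arabic*)]
\item The sets $A_1,W_1,\dots,A_h,W_h$ are pairwise disjoint, $B_i\subset W_i$ and $|B_i|=N$.
\item The tiles avoid every $A_i$ and $B_i$, and cover at most $\theta(|W_i|-N)$ vertices of $W_i$.
\item $|Z|\le\eta^3N$.
\end{enumerate}
We start with $h=0$, no tiles and $N=\lceil n/\eta^3\rceil$, and we stop once $Z$ is empty.

Suppose that $Z$ is non-empty and $h<R$. Then $N\geq\eta^{-3}$. Let $t$ be the largest order, not exceeding $\eps N$, of a descent from $\BB$. If there is none, let $t=0$. Call $z\in Z$ \emph{attached} if there are a colour $\chi$ and a $q$-set $I\subset[h]$ such that
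\[
d_\chi(\{z\},B_i)\geq2p\quad\text{and}\quad d_\chi(B_i,B_j)\geq2p\qquad\text{for all distinct }i,j\in I.
\]
Let $U$ be the set of vertices of $Z$ which are not attached, and put $L=t|Z|/(2N)$. A round has three steps.

\medskip\noindent\emph{Step 1: choosing the next tuple $\BB^+$ and its common size $N^+$.}
If $|U|\le L$, we call the round a \emph{descent round}. Put $N^+=t$, and let $\BB^+$ be a descent of order $t$, or a tuple of empty sets if $t=0$.

If $|U|>L$, we call it an \emph{extension round}. By Lemma \ref{lem:reservoir}, $U$ contains a reservoir $(A_{h+1},W_{h+1})$ with $|W_{h+1}|\geq\zeta|U|$. Put $B^+_{h+1}=W_{h+1}$ and $N^+=|W_{h+1}|$. For $i\le h$, choose independent uniformly random sets $B_i^+\subset B_i$ of size $N^+$. A vertex of $U$ forms a monochromatic $K_{q+1}$ with $q$ entries of a random element of $B_1\times\dots\times B_h$ with probability at most $2prR^q=1/(4R)$. So $\E[\mathcal Q(\BB^+)]\le\mathcal Q(\BB)+1/(4R)$. By convexity, $\E[\mathcal E(\BB^+)]\geq\mathcal E(\BB)$. Fix an outcome with $\Psi(\BB^+)\le\Psi(\BB)+1/(4R)$.

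In both cases $N^+\le\eps N$.

\medskip\noindent\emph{Step 2: covering all but at most $L$ of the attached vertices.}
If $t\geq\eta_0N/2$, then $L\geq\eta_0|Z|/4$. In this case we apply Corollary \ref{cor:greedy} to the set of attached vertices, with $\delta=\eta_0/4$.

Otherwise $t+1\le\eps N$, and there is no descent of order $t+1$. Let $X_1,\dots,X_h$ be the sets given by Lemma \ref{lem:descent} for this order. Put
\[
m=\lfloor\eta N\rfloor,\qquad\gamma=\max(2t/N,1/m),\qquad\bar N=\lceil(1-3\eps)N\rceil.
\]
Split the attached vertices into at most $rR^q$ classes according to a pair $(\chi,I)$ which witnesses that they are attached. To each class we apply Lemma \ref{lem:absorb} forty times in succession, in colour $\chi$, each time to the part of the class that is still uncovered. In each application, for $i\in I$, we let $V_i$ be a set of $\bar N$ vertices of $B_i\setminus(X_i\cup B_i^+)$ which lie in no tile so far. Such sets exist: by \eqref{eq:eta}, all these applications together use at most $\min(\eps,\theta/2)N$ vertices.

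We check the hypotheses of Lemma \ref{lem:absorb}, with $\bar N\geq N/2$ in place of $N$. Each vertex of the class has at least $(2p-3\eps)N\geq p\bar N$ neighbours of colour $\chi$ in $V_i$, which gives (1). A set $S\subset V_j$ of size at least $\xi\bar N$ has size at least $\eps N$, and $p\le d_\chi(B_i,B_j)-\eps$. So at most $t\le\gamma\bar N$ vertices of $V_i$ have fewer than $p|S|$ neighbours of colour $\chi$ in $S$, which gives (2). Finally, $1\le|Z|\le2\eta^2m\le\eta_0m$, $m\le\eta_0\bar N$ and $2t/N<\eta_0$, which gives (3).

At most a proportion $\gamma^2$ of each class stays uncovered. If $\gamma=1/m$, then nothing stays uncovered, since $|Z|<m^2$. If $\gamma=2t/N$, then at most $\gamma|Z|/4=L$ attached vertices do.

\medskip\noindent\emph{Step 3: restoring the conditions.}
In a descent round, at most $2L\le\eta^3N^+$ vertices of $Z$ remain. In an extension round, at most $2|U|\le2N^+/\zeta$ vertices of $Z$ remain outside the tiles and the new reservoir. We apply Corollary \ref{cor:greedy} to them with $\delta=\eta^3\zeta/2$, after which at most $\eta^3N^+$ remain.

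Now replace $\BB$ and $N$ by $\BB^+$ and $N^+$. Conditions (I1) and (I3) hold by construction. The new tiles avoid every $A_i$ and $B_i^+$. They use at most $\theta N/2\le\theta(N-N^+)$ vertices of each old $W_i$, and none of a new one. So (I2) holds as well.

\medskip\noindent\emph{Counting the tiles.}
A descent round with $t=0$ leaves $Z$ empty. After $h\le R$ extension rounds and $k$ descent rounds with $t\geq1$, we have $\mathcal E(\BB)\le\binom h2$, and hence
\[
\mathcal Q(\BB)-\frac14\le\Psi(\BB)\le\frac h{4R}-\frac{k\eps^4}{2R^2}.
\]
If $h=R$, then $\mathcal Q(\BB)=1$, which contradicts this inequality. So $h<R$ at all times. The inequality also gives $k\le R^2/\eps^4$. Thus $Z$ is empty after at most $R+R^2/\eps^4$ rounds.

Each round adds at most $40rR^qs+O\big(\alpha^{-1}\log(1/(\eta\zeta))\big)$ tiles. At the end, by (I2), each $A_i$ together with the uncovered part of $W_i$ can be partitioned into at most two tiles. This completes a monochromatic $\FF$-tiling of moderate size. \qed

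\subsection{Deducing Theorem \ref{thm:main} and Corollary \ref{cor:lambda}}\label{sec:deduce}

In this subsection $\FF$ is an arbitrary $d$-degenerate sequence. The lower bound below extends Pokrovskiy's observation about stars.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The middle inequality is clear. For the last one, define a sequence $\FF'$ as follows. For $m\le n$, let $F'_m$ be a diffuse graph on $m$ vertices which is a disjoint union of at most $\sigma(\FF,n)$ members of $\FF$. For $m>n$, let $F'_m$ be edgeless. Apply Theorem \ref{thm:diffuse} to $\FF'$, and split each tile into members of $\FF$.

For the first inequality, colour the edges of $K_m$ red and blue uniformly at random. Let $1\le j\le\log_4m$, let $J$ be a set of $j$ vertices, and prescribe a colour $\chi(a)$ for each $a\in J$. Consider the vertices $z\notin J$ such that, for every $a\in J$, the edge $az$ does not have colour $\chi(a)$. Their number is binomial with mean $(m-j)2^{-j}$. For large $m$ this mean is at least $\frac32m/4^j$ and at least $\frac34\sqrt m$. By the Chernoff bound, there are fewer than $m/4^j$ such vertices with probability $e^{-\Omega(\sqrt m)}$. There are only $e^{O(\log^2m)}$ choices of $J$ and $\chi$. Hence there is an absolute constant $m_0$ such that for $m\geq m_0$, with probability greater than $1/2$, every choice leaves at least $m/4^j$ such vertices.

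For $m_0\le m\le n$, some colouring with this property has a monochromatic $\FF$-tiling of size at most $\tau^*(\FF,n)$. Taking $\chi(a)$ to be the colour of the tile containing $a$, we see that the union of the tiles is diffuse. For $m<m_0$, the union of $m$ copies of $F_1$ is diffuse. Therefore $\sigma(\FF,n)\le m_0\tau^*(\FF,n)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lambda}]
Let $s=16\lceil\lambda\rceil$. By Theorem \ref{thm:main}, it suffices to show that $\sigma(\FF,n)\le s$ for all $n$. For $m\le s$, use $m$ copies of $F_1$. For $m>s$, take a disjoint union of $s$ members of $\FF$ whose orders are as equal as possible and sum to $m$. Each has order at least $m/(2s)$. Let $J$ be a set of at most $j$ vertices. We may assume that $4^j\le m$.

If $j\le s/2$, then $J$ misses at least $s/2$ of the members, so it leaves at least $m/4$ vertices undominated. Suppose that $j>s/2$. At least $s/2$ of the members contain at most $2j/s$ vertices of $J$. Each of these has at least $\lfloor x\rfloor$ undominated vertices, where $x=4^{-j/8}m/(2s)$. Since $j>8$, we have $x\geq4^{7j/8}/(4j)\geq1$. So at least $sx/4\geq m/4^j$ vertices are undominated, and the union is diffuse.

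Finally, suppose that $\Delta(F_m)\le\lambda m/\log_2m$. If $4^{\lambda j}\le m$, then $j$ vertices of $F_m$ dominate at most $m/2$ vertices. If $4^{\lambda j}>m$, there is nothing to prove.
\end{proof}

\section{Concluding remarks}

Some assumption of sparsity is necessary in Theorem \ref{thm:main}. Let $F_m$ consist of a clique of order $\lfloor\frac12\log_2m\rfloor$ together with isolated vertices. Every $2$-edge-coloured $K_m$ contains a monochromatic clique of this order, so $\tau_2(\FF)=1$. However, a typical colouring of $K_n$ with $256$ colours has no monochromatic clique of order greater than $\frac14\log_2n+2$. All its tiles have $O(\sqrt n)$ vertices, so $\tau_{256}(\FF)=\infty$. Here the obstruction is a superlinear Ramsey number, and we do not know whether there is any other.

\begin{problem}
Let $\FF$ be a sequence of diffuse graphs such that, for every $r$, the $r$-colour Ramsey number of $F_m$ is $O_r(m)$. Must $\tau_r(\FF)$ be finite for every $r$?
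\end{problem}

We have not found the best dependence on $d$ in Theorem \ref{thm:main}. A $\Delta$-bounded sequence has $\sigma(\FF,n)=O(\Delta)$, so the examples of Grinshpun and S\'ark\"ozy show that the factor in the last inequality must be at least exponential in $d$. Proving the inequality with a factor $\exp(O_r(d))$ would confirm Sudakov's conjecture.

Finally, Fox, Sankar, Simkin, Tidor and Zhou \cite{FSSTZ} showed that uniform hypergraphs whose $1$-skeleton has bounded degeneracy have linear Ramsey numbers. It would be interesting to know whether domination also governs their tiling numbers. Our use of regularity appears to be specific to graphs.

\end{document}
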